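# The integral motive of the stack of principal bundles on a curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Voevodsky motive of the stack of $G$-bundles on a smooth projective curve, for every split reductive group $G$. Only the characteristic and the torsion primes of $G$ are inverted. For $GL_n$ this proves a conjecture of Hoskins and Pepin Lehalleur, previously known with rational coefficients. For semisimple $G$ it gives the Behrend–Dhillon formula in the completed Grothendieck ring of Chow motives.

## 1. Introduction

Let $k$ be a field of exponential characteristic $p$. Let $C$ be a smooth projective geometrically connected curve over $k$, with genus $g$, Jacobian $J$ and symmetric powers $C^{(n)}$. Let $G$ be a split connected reductive group whose centre has dimension $z$ and whose root system has exponents $e_1,\dots,e_r\ge1$. The components $\mathrm{Bun}_G^d$ of the stack of $G$-bundles on $C$ are indexed by $d\in\pi_1(G)$.

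We work in Voevodsky's category $DM(k,\Lambda)$ of Nisnevich motives. Write $\{j\}=(j)[2j]$ and
$$Z(C,\Lambda\{e\})=\bigoplus_{n\ge0}M(C^{(n)})\{ne\}.$$

### Previous results

The cohomology of $\mathrm{Bun}_G$ was computed by Atiyah–Bott [AB], Teleman [Te], Heinloth–Schmitt [HS] and Gaitsgory–Lurie [GL]. Two motivic refinements have been conjectured.

Behrend and Dhillon [BD] conjectured a formula for the class of $\mathrm{Bun}_G$, for $G$ semisimple, in a quotient of the completed Grothendieck ring of varieties. It is a motivic form of Weil's Tamagawa number conjecture. They proved it for $G=SL_n$ and for $C=\mathbb P^1$.

Hoskins and Pepin Lehalleur [HP1, Conjecture 1.3] conjectured that, if $C(k)\ne\emptyset$, then
$$M(\mathrm{Bun}^d_{GL_n})\simeq M(J)\otimes M(B\mathbb G_m)\otimes\bigotimes_{i=1}^{n-1}Z(C,\Lambda\{i\}).\tag{1}$$
Here $\Lambda$ is any commutative ring. In positive characteristic they assume that $p\in\Lambda^\times$, or that $k$ is perfect and admits resolution of singularities. They proved (1) for $\Lambda=\mathbb Q$ in [HP2], where the integral case is stated as open.

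Related work concerns homological motives of $\mathrm{Bun}_G$ [AD], rational cohomology and Chow groups of Quot schemes [MN], and semiorthogonal decompositions of $\mathrm{Bun}_G$ into symmetric powers [Xu]. To my knowledge, no formula for the Voevodsky motive was known in positive genus outside type A, even rationally.

### New results

The *torsion primes* of $G$ are the primes dividing $|\pi_1(G_{\rm der})|$, together with:

- $2$, if $G$ has a factor of type $B_n$ ($n\ge3$), $D_n$ ($n\ge4$) or $G_2$;
- $2,3$, if it has a factor of type $F_4$, $E_6$ or $E_7$;
- $2,3,5$, if it has a factor of type $E_8$.

**Theorem A.** *Suppose that $p$ and the torsion primes of $G$ are invertible in $\Lambda$. Suppose that $C(k)\neq\emptyset$, or that $G$ is semisimple and simply connected. Then, for every $d$,*
$$M(\mathrm{Bun}_G^d)\simeq\big(M(J)\otimes M(B\mathbb G_m)\big)^{\otimes z}\otimes\bigotimes_{i=1}^rZ(C,\Lambda\{e_i\})\quad\text{in }DM(k,\Lambda).$$

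No torsion prime can be omitted from the hypothesis (Remark 7.1).

**Corollary B.** *Conjecture (1) holds in its full stated generality.*

Let $\widehat K$ be the dimensional completion of the Grothendieck ring of Chow motives with coefficients in $\Lambda$ (see §7), and let $\mathbb L$ be the Lefschetz class.

**Corollary C.** *Under the hypotheses of Theorem A, if $G$ is semisimple then*
$$[\mathrm{Bun}_G]=|\pi_1(G)|\;\mathbb L^{(g-1)\dim G}\prod_{i=1}^r\ \sum_{n\ge0}[C^{(n)}]\,\mathbb L^{-n(e_i+1)}\quad\text{in }\widehat K.$$

This is the image in $\widehat K$ of the Behrend–Dhillon conjecture, for all types and all genera. We do not prove the finer identity in their ring of varieties.

### Method

The approach comes from Zhao's classification of factorization gerbes on the Beilinson–Drinfeld Grassmannian for an arbitrary "motivic" theory of gerbes [Zha, §6]. Zhao produces enough objects from line bundles and controls them by restriction away from the diagonals. He then uses base change to compare on single fibres, where purity and $\mathbb A^1$-invariance reduce the question to Schubert combinatorics. For tori, he replaces the Grassmannian by a space of coloured points on the curve.

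We apply this scheme to the motive itself, using cycles of all dimensions. The homology of the affine Grassmannian is a polynomial ring $\Lambda[x_1,\dots,x_r]$. We place the class $x_i$ at each point of a divisor of colour $i$ and extend across the diagonals by closure (§4). This involves no denominators. On each fibre, coloured divisors then correspond bijectively to monomials, which gives the isomorphism (§5).

The passage from the Grassmannian to $\mathrm{Bun}_G$ (§3) is a Nisnevich version of the contractibility theorems of Gaitsgory [Ga] and Gaitsgory–Lurie [GL]. It uses Barlev's model for rational maps [Ba].

## 2. Motives of prestacks

It suffices to prove Theorem A when $\Lambda\subset\mathbb Q$ is obtained from $\mathbb Z$ by inverting $p$ and the torsion primes. We may also assume that $k$ is perfect [CD, Proposition 8.1]. We make both assumptions through §6. Schemes are separated and of finite type over $k$ unless stated otherwise. Chow groups have coefficients in $\Lambda$.

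Let $D(S)$ be the compactly generated stable $\infty$-category $DM_{\rm cdh}(S,\Lambda)$. For $a:S\to\operatorname{Spec}k$, put $\omega_S=a^!\Lambda$. We use the following standard facts.

**(F1)** The categories $D(S)$ have the six operations and satisfy localization. The functors $f_!$ and $f^!$ preserve colimits. In a cartesian square, $f'_!u'^!\simeq u^!f_!$ if $f$ is proper or $u$ is smooth. The object $M(S)=a_!\omega_S$ is Voevodsky's motive of $S$ and satisfies the Künneth formula [CD].

**(F2)** If $f$ is finite, radicial and surjective, then $f^!$ is an equivalence [EK]. If $f$ is finite étale of degree $n$, then multiplication by $n$ factors through $f_!f^!$.

**(F3)** If $S$ is smooth and connected and $\pi:X\to S$ is projective, then
$$\operatorname{Hom}(\omega_S\{m\},\pi_!\omega_X)=CH_{\dim S+m}(X).$$
For a map $f:S'\to S$ of smooth schemes, $f^!$ induces the refined Gysin map on these groups ([CD, §8], [DJK, §4]; see also [Jin]). For smooth $S$ we have $\operatorname{Hom}(\Lambda_S,\Lambda_S\{j\}[1])=0$ for all $j$.

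A *prestack* is a presheaf of spaces on affine $k$-schemes of finite type. For a prestack $Y$ over a scheme $S$ and $\mathcal F\in D(S)$, put
$$M_S(Y;\mathcal F)=\operatorname*{colim}_{S'\to Y}f_!f^!\mathcal F,$$
where $S'$ is affine and $f:S'\to S$ is the composite. Write $M_S(Y)=M_S(Y;\omega_S)$ and $M=M_{\operatorname{Spec}k}$. These functors preserve colimits in $Y$. By Zariski descent they have the usual values on schemes.

Call a map $Y\to X$ of prestacks *acyclic* if $M(Y\times_XS)\simeq M(S)$ for every affine $S\to X$. Every base change of an acyclic map induces an isomorphism on $M$. Call $U\to X$ a *cover* if the map $|U_\bullet|\to X$ from the realization of its Čech nerve is acyclic. A map with a section is a cover.

Say that a map of schemes $U\to S$ has *index one* if, in each fibre, the degrees of the closed points generate the unit ideal of $\Lambda$.

**Lemma 2.1.**

(a) *Let $U\to X$ be a cover. If $Y\times_XU\to U$ is acyclic, or is a cover, then the same holds for $Y\to X$.*

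(b) *A smooth or proper map $u:U\to S$ of index one is a cover.*

*Proof.* (a) For acyclicity, pull back to an affine $S\to X$ and compare the two sides termwise on the Čech nerve of $U$. For covers, apply this to the realization of the Čech nerve of $Y\to X$.

(b) The hypothesis is stable under base change. So it suffices to show that the cone $Q$ of $M_S(|U_\bullet|)\to\omega_S$ vanishes. The Čech nerve splits over $U$, so $u^!Q=0$ by (F1).

By localization and noetherian induction, it is enough to show that each integral closed subscheme of $S$ has a dense open $S'$ on which the $!$-restriction $Q'$ of $Q$ vanishes. Over its generic point, choose closed points of the fibre of $U$ whose degrees generate the unit ideal. For small $S'$ they spread out to $S$-maps $S_j\to U$, where $S_j\to S'$ is a finite radicial surjection followed by a finite étale map. The $!$-pullback of $Q'$ to each $S_j$ is zero. By (F2), each of the degrees kills $Q'$. Hence $Q'=0$. ∎

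The same spreading argument gives a useful remark. If a possibly infinite disjoint union of smooth $S$-schemes has index one, then so does a finite subunion.

Let $D_c\subset D(k)$ be generated under colimits and extensions by the objects $M(X)\{j\}$ with $X$ smooth and $j\ge c$. Its objects are $c$-connective for the homotopy $t$-structure, so $\bigcap_cD_c=0$.

**Lemma 2.2.** *Let $\mathfrak X$ be an increasing union of open substacks $[Y/GL_n]$, with $Y$ smooth and quasi-projective. If $\mathfrak U\subset\mathfrak X$ is open with complement of codimension at least $c$, then the cone of $M(\mathfrak U)\to M(\mathfrak X)$ lies in $D_c$.*

*Proof.* For a smooth scheme, stratify the complement by smooth schemes and use the Gysin triangles. For $[Y/GL_n]$, apply this termwise to the Čech nerve of $Y\to[Y/GL_n]$. This map is a cover because $GL_n$-torsors are Zariski locally trivial. Then pass to the union. ∎

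The lemma applies to $\mathrm{Bun}_G$. In [HP1], the motive of a smooth stack is defined as $\operatorname{colim}M(U_m)$. Here the schemes $U_m$ are open in vector bundles over an exhausting sequence of open substacks, and the codimensions of their complements tend to infinity. Vector bundles are acyclic, so Lemma 2.2 shows that this definition agrees with ours.

## 3. Rational trivializations

Let $T\subset G$ be a split maximal torus. Let $H$ be the simply connected cover of $G_{\rm der}$, with corresponding maximal torus $T_H$ and a Borel subgroup $H_+\supset T_H$. The torus $T$ acts on $H$ by conjugation.

In §§3–5 we fix a smooth connected quasi-projective scheme $B$ and a $T$-bundle $\mathcal L$ on $B\times C$. Twisting by $\mathcal L$ gives group schemes $\mathcal H_+\subset\mathcal H$ on $B\times C$. Let $\mathrm{Bun}_{\mathcal H}\to B$ be the stack of $\mathcal H$-bundles. When $G$ is semisimple and simply connected, one only needs $B=\operatorname{Spec}k$ and $\mathcal H=G$.

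For affine $S$, let $\mathcal W(S)$ be the filtered poset of supports of relative effective Cartier divisors on $C_S=S\times C$. Put
$$\mathcal K(S)=\operatorname*{colim}_{W\in\mathcal W(S)}\mathcal O(C_S\setminus W).$$
This is an algebra over $F=k(C)$. For an $F$-variety $V$, define the prestack $V^{\rm rat}$ by $V^{\rm rat}(S)=V(\mathcal K(S))$.

**Lemma 3.1.** *A closed subset of $C_S$ that contains no fibre lies in some $W\in\mathcal W(S)$.*

*Proof.* Using a finite map $C\to\mathbb P^1$, we may assume $C=\mathbb P^1$. The subset is cut out by binary forms $f_1,\dots,f_m$ of a common degree $n$. The form
$$\sum_iX^{(i-1)(n+1)}Y^{(m-i)(n+1)}f_i$$
vanishes on the subset. Its coefficients are all the coefficients of all the $f_i$, so it is nonzero on every fibre. ∎

Let $V'\subset V$ be open. By the lemma, $v\in V^{\rm rat}(S)$ lies in $V'^{\rm rat}(S)$ exactly when each value $v_s\in V(\kappa(s)(C))$ lies in $V'$. This is an open condition on $s$. So an open covering of $V$ gives an open covering of $V^{\rm rat}$.

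**Lemma 3.2.** $M(H_F^{\rm rat})\simeq\Lambda$.

*Proof.* First let $V\subset\mathbb A^n_F$ be a nonempty open subset. Choose a nonzero polynomial $\varphi$ with $\{\varphi\ne0\}\subset V$. Let $\varphi_\delta$ be its homogeneous part of top degree $\delta$, and choose $h_0\in F^n$ with $\varphi_\delta(h_0)\ne0$. Choose $u\in F$ with a pole at some closed point $y$.

Let $Y\subset V^{\rm rat}$ be a subpresheaf generated by finitely many sections. Over all geometric points, the values $f$ of these sections have poles of uniformly bounded order above $y$. Put $h=u^Nh_0$. For a scalar $\tau\neq0$,
$$\varphi\big((1-\tau)f+\tau h\big)=\tau^\delta\varphi_\delta(h_0)u^{N\delta}+\sum_{j<\delta}c_ju^{Nj}.$$
The pole orders of the $c_j$ above $y$ are bounded independently of $f$, $\tau$ and $N$. For one sufficiently large $N$, the expression is therefore always nonzero. So $(f,\tau)\mapsto(1-\tau)f+\tau h$ is an $\mathbb A^1$-homotopy inside $V^{\rm rat}$, from the inclusion of $Y$ to a constant map.

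Write $\widetilde M$ for the fibre of $M\to\Lambda$. We have shown that each map $\widetilde M(Y)\to\widetilde M(V^{\rm rat})$ is zero. Since $V^{\rm rat}$ is the filtered union of the $Y$, every map from a compact object to $\widetilde M(V^{\rm rat})$ is zero. Thus $M(V^{\rm rat})\simeq\Lambda$.

Finally, cover $H_F$ by finitely many $H(F)$-translates of the big cell. All their intersections are isomorphic to nonempty open subsets of affine space. The Čech nerve identifies $M(H_F^{\rm rat})$ with the chain complex of a simplex. ∎

The next lemma uses Steinberg's method of reduction to tori [St]; compare [Se, §4].

**Lemma 3.3.** *Let $\ell$ be a prime that is not a torsion prime of $H$. Let $K\supset k$ be a perfect field whose absolute Galois group is pro-$\ell$. Then $H^1(K(C),H)=1$.*

*Proof.* Put $E=K(C)$. We may assume that $H$ is almost simple. The groups $SL_n$ and $Sp_{2n}$ have no nontrivial torsors over fields. In all other cases $\ell$ is odd.

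For $G_2$, the norm form of an octonion algebra over $E$ is isotropic over $\bar K(C)$ by Tsen's theorem. It is thus isotropic over an extension of odd degree, hence over $E$ by Springer's theorem. So the algebra is split.

In the remaining cases, let $P$ be a torsor. By unirationality, its automorphism group has a regular semisimple $E$-point $\gamma$. Steinberg's section of the adjoint quotient gives $\gamma_0\in H(E)$ geometrically conjugate to $\gamma$. Then $\{q\in P:\gamma q=q\gamma_0\}$ is a reduction of $P$ to the maximal torus $T'=Z_H(\gamma_0)$.

Torsors under tori are trivial over the $C_1$-field $\bar K(C)$. So $H^1(E,T')$ is $\ell$-primary, and it remains to show that it has no $\ell$-torsion. After an extension of degree prime to $\ell$, Galois acts on $X_*(T')\cong X_*(T_H)$ through a Sylow $\ell$-subgroup $\Sigma$ of the Weyl group. By Hilbert 90, it suffices that $X_*(T_H)\otimes\mathbb Z_{(\ell)}$ be a summand of a permutation $\Sigma$-module. We check this by type.

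- For $B_n$ and $D_n$, the module is $\mathbb Z_{(\ell)}^n$, and we may take $\Sigma\subset S_n$.
- For $F_4$, we have $\Sigma=1$.
- For $E_6,E_7,E_8$, the Weyl groups have orders $2^7\,3^4\,5$, $\;2^{10}\,3^4\,5\cdot7$ and $2^{14}\,3^5\,5^2\,7$. So for $E_n$ we may take $\Sigma\subset S_n$. The lattice is the orthogonal complement of $(3;1,\dots,1)$ in the permutation module $\mathbb Z^{1,n}$. This invariant vector has square $9-n$, which is prime to $\ell$. ∎

Let $\mathrm{Gr}^{\rm rat}$ be the prestack whose $S$-points consist of a map $S\to B$, an $\mathcal H$-bundle $P$ on $C_S$, and an element of $P(\mathcal K(S))$.

**Proposition 3.4.** *The map $\mathrm{Gr}^{\rm rat}\to\mathrm{Bun}_{\mathcal H}$ is acyclic.*

*Proof.* Let $P\in\mathrm{Bun}_{\mathcal H}(S)$ with $S$ affine. If $\mathcal L$ and $P$ are trivial over $\mathcal K(S)$, then the fibre over $P$ is $S\times H_F^{\rm rat}$. This is acyclic over $S$ by Lemma 3.2 and the Künneth formula. By Lemma 2.1, it suffices to achieve this triviality after a smooth base change of index one. We use Borel reductions, following Drinfeld–Simpson [DS].

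Let $\mathcal T$ be the relative tangent bundle of $P/\mathcal H_+\to C_S$. Let $U\to S$ be the scheme of sections $\sigma$ with $H^1(\sigma^*\mathcal T)=0$. It is smooth and locally of finite type. The group $\mathcal H_+$ is an iterated extension of copies of $\mathbb G_m$ and of line bundles. So $\mathcal L$ and $P$ are trivial over $\mathcal K(U')$ for all small enough affine opens $U'\subset U$. It remains to see that $U\to S$ has index one.

Fix $s\in S$ and a prime $\ell\notin\Lambda^\times$. Let $K$ be the fixed field of a Sylow $\ell$-subgroup of the absolute Galois group of the perfect closure of $\kappa(s)$. The finite subextensions of $K/\kappa(s)$ have degree prime to $\ell$, so it suffices to show that $U_s(K)\neq\emptyset$.

By Lemma 3.3, we may trivialize $\mathcal L$ and $P$ over $K(C)$. Sections $\sigma$ over $C_K$ then correspond to maps $f:C_K\to H/H_+$. The bundle $\mathcal T$ is filtered by line bundles $\mathcal M_\alpha$ indexed by the positive roots. Their generic fibres are the corresponding line bundles $M_\alpha$ on $H/H_+$. Heights defined by two models differ by a bounded function. So $\deg\sigma^*\mathcal M_\alpha-\deg f^*M_\alpha$ is bounded independently of $f$.

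Take a regular dominant cocharacter $\lambda$. Since $K$ is infinite, there is a $K$-point of $H/H_+$ lying in both opposite open Bruhat cells. Its $\lambda$-orbit extends to a map $\mathbb P^1_K\to H/H_+$, on which $M_\alpha$ has degree $\langle\alpha-w_0\alpha,\lambda\rangle>0$. Precompose with a map $C_K\to\mathbb P^1_K$ of large degree. Then every $\sigma^*\mathcal M_\alpha$ has degree greater than $2g-2$, so $\sigma\in U_s(K)$. ∎

## 4. Factorizable cycles

For $S\to B$ and the support $W$ of a relative effective divisor on $C_S$, let $\mathrm{Gr}_{S,W}\to S$ classify $\mathcal H$-bundles with a trivialization off $W$. It is ind-projective, and it depends only on the formal neighbourhood of $W$. It *factorizes*: disjoint unions of divisors give fibre products [Zhu, §3.1].

The affine Grassmannian $\mathrm{Gr}_H=H((t))/H[[t]]$ is paved by Iwahori orbits. These are affine spaces defined over $\mathbb Z$, with finitely many in each dimension [Fa]. Their closures, the Schubert varieties, form a basis of
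$$A=\bigoplus_jCH_j(\mathrm{Gr}_H).$$
In particular, $A$ is independent of the field. Schubert varieties are preserved by $T[[t]]$ and by changes of uniformizer. Their classes therefore make sense in the Grassmannian of $\mathcal H$ at any point of the curve.

Over $\mathbb C$, let $\Omega\subset H(\mathbb C[t^{\pm1}])$ be the group of polynomial loops $\gamma$ in a compact form $H_c$ with $\gamma(1)=1$. The map $\Omega\to\mathrm{Gr}_H(\mathbb C)$ is a homeomorphism, and $\Omega$ is homotopy equivalent to the group of all based loops in $H_c$ [PS, Chapter 8]. We give $A=H_{2*}(\Omega,\Lambda)$ the Pontryagin product, which is commutative.

The next two lemmas are classical in substance; the first goes back to Bott [Bot].

**Lemma 4.1.** *We have $A=\Lambda[x_1,\dots,x_r]$ for suitable classes $x_i\in CH_{e_i}(\mathrm{Gr}_H)$.*

*Proof.* Let $\mathbb F$ be $\mathbb Q$, or $\mathbb F_\ell$ with $\ell\notin\Lambda^\times$. Then $H^*(H_c,\mathbb F)$ is an exterior algebra on generators of degrees $2e_i+1$ [Bor]. Consider the multiplicative Eilenberg–Moore spectral sequence
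$$\operatorname{Ext}_{H^*(H_c,\mathbb F)}(\mathbb F,\mathbb F)\Rightarrow H_*(\Omega,\mathbb F).$$
It starts from a polynomial algebra on generators of degrees $2e_i$, so it collapses. Hence $A\otimes\mathbb F$ is polynomial on generators of dimensions $e_i$.

As this holds for every $\mathbb F$, the module $A_+/A_+^2$ is free over $\Lambda$ with a basis in dimensions $e_i$. Lifts of this basis generate $A$. They are algebraically independent by comparison of ranks. ∎

**Lemma 4.2.** *Let $k$ be algebraically closed, and let $a_1,\dots,a_N\in k$ be distinct. Let $\mathcal G\to\mathbb A^1_u$ be the Grassmannian of $H$ for the curve $\mathbb A^1_v$ and the divisor $\prod_i(v-a_iu)=0$. It is $\mathbb G_m\times\mathrm{Gr}_H^N$ over $u\ne0$, and its fibre at $0$ is $\mathrm{Gr}_H$. The specialization map $A^{\otimes N}\to A$ is multiplication.*

*Proof.* First let $k=\mathbb C$. The family is ind-proper and trivial over $\mathbb C^\times$, so $H_*(\mathcal G_0)\simeq H_*(\mathcal G)$. Specialization is the resulting map $H_*(\mathcal G_1)\to H_*(\mathcal G_0)$. Consider the continuous family of maps
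$$\Phi_u:\Omega^N\to\mathcal G_u,\qquad(\gamma_i)\mapsto\gamma_1(v-a_1u)\cdots\gamma_N(v-a_Nu).$$
The map $\Phi_0$ is multiplication of loops. The $i$-th component of $\Phi_1$ is the coset of
$$\Big(\prod_{j<i}\gamma_j(t+a_i-a_j)\Big)\gamma_i(t).$$
Move each constant $a_i-a_j$ to $1$ inside $\mathbb C^\times$. Then rescale $t$ to $0$ in the bracketed factors. Since $\gamma_j(1)=1$, this is a homotopy from $\Phi_1$ to the standard homeomorphism $\Omega^N\to\mathrm{Gr}_H(\mathbb C)^N$. This proves the lemma over $\mathbb C$, and hence in characteristic zero.

In positive characteristic, lift the $a_i$ to the ring $O$ of Witt vectors. Their differences are units, so $\mathcal G$ is defined over $O[u]$ and is a product over $O[u^{\pm1}]$. Take the closure of a product of Schubert schemes. Intersect it with the Cartier divisors $u=0$ and $p=0$. The result does not depend on the order [Fu, Theorem 2.4 and §20.1].

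One order gives the specialization over $k$. The other gives the characteristic zero answer, followed by reduction modulo $p$. That reduction preserves Schubert classes, because the paving is defined over $\mathbb Z$. ∎

For $\mathbf n=(n_1,\dots,n_r)\in\mathbb N^r$, put
$$C^{(\mathbf n)}=\prod_iC^{(n_i)},\qquad \mathrm{Div}_{\mathbf n}=B\times C^{(\mathbf n)},\qquad m(\mathbf n)=\sum_in_ie_i.$$
A point of $C^{(\mathbf n)}$ is a tuple $\mathbf D=(D_1,\dots,D_r)$ of effective divisors. Write $|\mathbf D|$ for the support of $\sum D_i$. Let $\pi:\mathrm{Gr}_{\mathbf n}\to\mathrm{Div}_{\mathbf n}$ be the Grassmannian of $\mathcal H$ for the universal $|\mathbf D|$.

We construct a cycle $\xi_{\mathbf n}$ on $\mathrm{Gr}_{\mathbf n}$. Let $N=\sum n_i$. Over the locus of distinct points in $B\times C^N$, the Grassmannian is a product of $N$ one-point Grassmannians. Write each $x_i$ as a combination of Schubert varieties, and form the relative cycle
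$$x_1^{\times n_1}\times\dots\times x_r^{\times n_r}.$$
It is invariant under $\prod_i S_{n_i}$, which acts freely on this locus. So it is the pullback of a unique cycle on the corresponding open part of $\mathrm{Gr}_{\mathbf n}$. Let $\xi_{\mathbf n}$ be the closure of that cycle. It has dimension $\dim\mathrm{Div}_{\mathbf n}+m(\mathbf n)$.

Zariski locally on $\mathrm{Div}_{\mathbf n}$, the bundle $\mathcal L$ is trivial near the universal divisor. There $\xi_{\mathbf n}$ is the product of $B$ with the cycle for the constant group $H$. Hence the formation of $\xi_{\mathbf n}$ commutes with Gysin pullback along any map $B'\to B$ of smooth schemes.

**Lemma 4.3.** *Let $(b,\mathbf D)\in\mathrm{Div}_{\mathbf n}(\bar k)$. The Gysin restriction of $\xi_{\mathbf n}$ to the fibre $\prod_{y\in|\mathbf D|}\mathrm{Gr}_H$ is*
$$\bigotimes_{y\in|\mathbf D|}\ \prod_{i=1}^rx_i^{\operatorname{mult}_yD_i}.$$

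*Proof.* We may assume $k=\bar k$, $B=\operatorname{Spec}k$ and $\mathcal H=H$. Lift $\mathbf D$ to $(y_1,\dots,y_N)\in C^N$. Choose an étale coordinate centred at each point of $|\mathbf D|$, and choose distinct $a_1,\dots,a_N\in k$.

On a small étale neighbourhood $(\Delta,0)$ of $0\in\mathbb A^1_u$ there is a map $\Delta\to C^N$ whose $j$-th component is the point near $y_j$ with coordinate $a_ju$. After shrinking $\Delta$, these points are distinct over $\Delta\setminus0$.

The Gysin pullback of $\xi_{\mathbf n}$ to $\Delta$ restricts to the product cycle over $\Delta\setminus0$. By functoriality of Gysin maps, the class we want is the specialization of that product cycle at $0$.

By factorization, the Grassmannian over $\Delta$ is a product indexed by $y\in|\mathbf D|$. Each factor is pulled back from a family as in Lemma 4.2. Specialization commutes with exterior products [Fu, §§20.2–20.3], so that lemma gives the formula. ∎

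## 5. From fibres to the global isomorphism

By (F3), the cycle $\xi_{\mathbf n}$ defines a morphism $\omega\{m(\mathbf n)\}\to\pi_!\omega$ in $D(\mathrm{Div}_{\mathbf n})$. Let $Y\to\mathrm{Div}_{\mathbf n}$ be a prestack. Apply $M_{\mathrm{Div}_{\mathbf n}}(Y;-)$, use proper base change for $\pi$, and push forward to $k$. This gives a map
$$M(Y)\{m(\mathbf n)\}\longrightarrow M(Y\times_{\mathrm{Div}_{\mathbf n}}\mathrm{Gr}_{\mathbf n}).\tag{2}$$
It is a natural transformation of $\infty$-functors of $Y$, because it is induced by a single morphism of coefficients.

Put
$$\mathsf Z=\bigotimes_iZ(C,\Lambda\{e_i\})=\bigoplus_{\mathbf n}M(C^{(\mathbf n)})\{m(\mathbf n)\}.$$
Take $Y=\mathrm{Div}_{\mathbf n}$ in (2), compose with $\mathrm{Gr}_{\mathbf n}\to\mathrm{Gr}^{\rm rat}$, and sum over $\mathbf n$. We obtain
$$\phi_B:\ M(B)\otimes\mathsf Z\longrightarrow M(\mathrm{Gr}^{\rm rat})\xrightarrow{\ \sim\ }M(\mathrm{Bun}_{\mathcal H}).$$
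The second arrow is an isomorphism by Proposition 3.4. In the homotopy category, $\phi_B$ is natural in $B$.

We now write the first arrow as a colimit of local maps. Let $\mathcal R$ be the category of pairs $(S,W)$, where $S$ is an affine scheme with a map to $B$ and $W\in\mathcal W(S)$. A morphism $(S,W)\to(S',W')$ is a $B$-map $S\to S'$ carrying $W$ into $W'$.

Let $\mathrm{Div}_{\mathbf n,S,W}\subset S\times C^{(\mathbf n)}$ be the subpresheaf defined by the set-theoretic condition $|\mathbf D|\subset W$. It is the formal completion along a closed subset that is finite over $S$. Both $\mathrm{Div}_{\mathbf n,S,W}$ and $\mathrm{Gr}_{S,W}$ are covariant functors on $\mathcal R$.

**Lemma 5.1.** *In prestacks,*
$$\operatorname*{colim}_{\mathcal R}\mathrm{Gr}_{S,W}=\mathrm{Gr}^{\rm rat},\qquad\operatorname*{colim}_{\mathcal R}\mathrm{Div}_{\mathbf n,S,W}=\mathrm{Div}_{\mathbf n}.$$
*The same holds over the full subcategory where $W\supset S\times W_0$, for any fixed finite set $W_0$ of closed points of $C$.*

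*Proof.* Evaluate on an affine scheme $S_0$. The first colimit becomes the classifying space of the category of tuples $(S,W,f,y)$, where $f:S_0\to S$ and $y$ is a point of $\mathrm{Gr}_{S,W}$ over $f$.

Consider the full subcategory where $S=S_0$ and $f=\mathrm{id}$. Its inclusion has a right adjoint, given by pulling $W$ back to $S_0$. So it has the same classifying space. For each map $S_0\to B$, this space is a filtered colimit of sets over $W\in\mathcal W(S_0)$, and we obtain $\mathrm{Gr}^{\rm rat}(S_0)$. The other statements are proved in the same way. ∎

Define objects of $D(S)$ by
$$\mathcal A_{S,W}=M_S(\mathrm{Gr}_{S,W}),\qquad\mathcal Z_{S,W}=\bigoplus_{\mathbf n}M_S(\mathrm{Div}_{\mathbf n,S,W})\{m(\mathbf n)\}.$$
By ind-properness, their formation commutes with $!$-pullback in $S$.

A *split point* is a point $s\in S(k')$, with $k'/k$ finite, such that $W_s$ consists of $k'$-rational points. Define the *fibre* of $\mathcal E\in D(S)$ at $s$ to be $\bigoplus_j\operatorname{Hom}(\Lambda\{j\},s^!\mathcal E)$. The fibre of $\mathcal A_{S,W}$ is $A^{\otimes W_s}$. The fibre of $\mathcal Z_{S,W}$ is the free module on the tuples $\mathbf D$ supported in $W_s$.

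**Lemma 5.2.** *Let $\mathcal E$ be $\mathcal Z_{S,W}$ or $\mathcal A_{S,W}$. If $\psi:\mathcal E\to\mathcal A_{S,W}$ is bijective on fibres at all split points, then $\psi$ is an isomorphism.*

*Proof.* By localization and noetherian induction, it suffices to treat a dense open of an integral $S$. By (F2), we may also make a finite radicial base change. So we may assume the following:

- $S$ is smooth and connected;
- the reduced scheme $W$ is finite étale over $S$;
- near $W$, the bundle $\mathcal L$ is trivial and $W$ is cut out by one function $t$.

The completion of $C_S$ along $W$ is then $\operatorname{Spf}\mathcal O(W)[[t]]$. Hence $\mathrm{Gr}_{S,W}$ is the Weil restriction of $W\times\mathrm{Gr}_H$ along $W\to S$.

For finite étale $S$-schemes $S'$ and $S''$, (F3) gives
$$\begin{aligned}\operatorname{Hom}\big(M_S(S')\{i\},M_S(S'')\{j\}\big)&=CH^{j-i}(S'\times_SS''),\\ \operatorname{Hom}\big(M_S(S')\{i\},M_S(S'')\{j\}[1]\big)&=0.\end{aligned}\tag{3}$$

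On a Galois cover of $S$ splitting $W$, the Weil restriction becomes a power of $\mathrm{Gr}_H$, and the descent datum permutes the factors. Filter this power by the total dimension of the product cells. The filtration descends to $S$. Permuting factors is linear on cells, so the $j$-th stratum is a vector bundle of rank $j$ over a finite étale $S$-scheme $S_j$.

By properness and localization, $\mathcal A_{S,W}$ has an exhaustive filtration with graded pieces $M_S(S_j)\{j\}$. By the second line of (3), the filtration splits:
$$\mathcal A_{S,W}\simeq\bigoplus_jM_S(S_j)\{j\}.$$
The object $\mathcal Z_{S,W}$ has the same form. Indeed, the reduced scheme underlying $\mathrm{Div}_{\mathbf n,S,W}$ becomes a finite disjoint union of sections once $W$ is split, and only finitely many $\mathbf n$ have a given value of $m(\mathbf n)$.

All these summands are compact, so $\psi$ is determined by its matrix. By (3), the entry from index $i$ to index $j$ vanishes unless $0\le j-i\le\dim S$.

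A diagonal entry is a map of permutation $\Lambda[\pi_1(S)]$-modules. Its underlying linear map is the degree $j$ part of the fibre of $\psi$ at a split point. So the diagonal part $\delta$ of $\psi$ is invertible. Write $\psi=\delta(1+\nu)$. The endomorphism $\nu$ strictly raises the index, so $\nu^{\dim S+1}=0$ by (3). Hence $\psi$ is invertible. ∎

**Theorem 5.3.** *The map $\phi_B:M(B)\otimes\mathsf Z\to M(\mathrm{Bun}_{\mathcal H})$ is an isomorphism.*

*Proof.* A trivialization off $|\mathbf D|$ restricts to a trivialization off any $W\supset|\mathbf D|$. This gives maps
$$\mathrm{Div}_{\mathbf n,S,W}\times_{\mathrm{Div}_{\mathbf n}}\mathrm{Gr}_{\mathbf n}\to\mathrm{Gr}_{S,W}.$$
Composing with (2), we get a natural transformation of functors on $\mathcal R$:
$$\bigoplus_{\mathbf n}M(\mathrm{Div}_{\mathbf n,S,W})\{m(\mathbf n)\}\longrightarrow M(\mathrm{Gr}_{S,W}).\tag{4}$$
By Lemma 5.1, its colimit is the first arrow in $\phi_B$. So it suffices to show that each map (4) is an isomorphism.

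Carry out the construction (2) over $S\times C^{(\mathbf n)}$ and push forward only to $S$. This exhibits (4) as the $!$-pushforward to $k$ of a map $\psi:\mathcal Z_{S,W}\to\mathcal A_{S,W}$. The formation of $\psi$ commutes with $!$-pullback in $S$. By (F3) and Lemma 4.3, its fibre at a split point $s$ is
$$\mathbf D\longmapsto\bigotimes_{y\in W_s}\ \prod_ix_i^{\operatorname{mult}_yD_i}.$$
By Lemma 4.1, this sends a basis bijectively to the monomial basis of $A^{\otimes W_s}$. Lemma 5.2 finishes the proof. ∎

Taking $B=\operatorname{Spec}k$ proves Theorem A for simply connected semisimple groups, with no assumption on $C(k)$.

## 6. Proof of Theorem A in general

Fix $x\in C(k)$ and a cocharacter $\lambda\in X_*(T)$ lifting $d$. Choose a complement $T_1\cong\mathbb G_m^z$ to the subtorus $T\cap G_{\rm der}$ of $T$. Put
$$\mathfrak B=\mathrm{Bun}^0_{T_1}\cong(J\times B\mathbb G_m)^z.$$
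Let $\mathcal L$ be the $T$-bundle on $\mathfrak B\times C$ induced by the universal $T_1$-bundle and twisted by $\mathcal O(\lambda x)$. It identifies $\mathfrak B$ with the component of $\mathrm{Bun}_{G/G_{\rm der}}$ lying under $\mathrm{Bun}^d_G$.

Let $B_N=(J\times\mathbb P^N)^z\to\mathfrak B$ be the standard maps. After pullback to a scheme, $\operatorname{colim}B_N\to\mathfrak B$ is Zariski locally a product with $(\mathbb A^\infty\setminus0)^z$, whose motive is $\Lambda$. So this map is acyclic. With $Y_N=\mathrm{Bun}_G^d\times_{\mathfrak B}B_N$, we get
$$M(\mathrm{Bun}_G^d)=\operatorname{colim}M(Y_N),\qquad M(\mathfrak B)=\operatorname{colim}M(B_N).$$

Let $X_N$ be the stack $\mathrm{Bun}_{\mathcal H}$ for the pair $(B_N,\mathcal L)$. Let $\mu=\ker(H\to G_{\rm der})$. It is a product of groups $\mu_n$, and its order is invertible in $\Lambda$. Twisting by $\mathcal L$ identifies $Y_N$ with the neutral component of the stack of $\mathcal H/\mu$-bundles. So there are maps $\rho:X_N\to Y_N$, compatible in $N$. They are isomorphisms if $\mu=1$, for instance if $G=GL_n$.

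Theorem 5.3 gives compatible isomorphisms $M(B_N)\otimes\mathsf Z\simeq M(X_N)$. Theorem A now follows from the next proposition by taking sequential colimits.

**Proposition 6.1.** *The map $M(\rho):M(X_N)\to M(Y_N)$ is an isomorphism.*

*Proof.* Write $X=X_N$ and $Y=Y_N$. The obstruction to lifting an $\mathcal H/\mu$-bundle, fppf locally on the base, is its degree in $R^2\mathrm{pr}_*\mu=\pi_1(G_{\rm der})$. This vanishes on $Y$. So $\rho$ is a torsor under
$$\Gamma=\mathrm{Bun}_\mu\cong J_\mu\times B\mu,$$
where $J_\mu$ is the finite group scheme of $\mu$-torsors trivialized at $x$. It has order $|\mu|^{2g}$.

*Step 1: $\rho$ is a cover.* Over an affine $S\to Y$, the stack $X_S$ is a $\mu$-gerbe over a $J_\mu$-torsor $S'\to S$. The map $S'\to S$ is finite flat of invertible degree, so it is a cover by Lemma 2.1(b).

The index of a Brauer class divides a power of its period. So over each residue field of $S'$, the gerbe has a point in an extension of invertible degree. Every field-valued point of an algebraic stack lifts to a smooth chart [LMB, Théorème 6.3], and the gerbe is smooth over $S'$. Hence $\rho$ acquires a section after a further smooth base change of index one. Now apply Lemma 2.1.

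*Step 2: for $k'/k$ finite, every $\eta\in\Gamma(k')$ acts trivially on $M(X_{k'})$.* We may take $k'=k$. Let $\theta$ be the automorphism $P\mapsto P\times^\mu\eta$ of $X$. Choose a section $\sigma$ of the $T_H$-bundle $T_H\times^\mu\eta$ off a finite set $W_0\subset C$.

If $W\supset S\times W_0$, then a trivialization of $P$ off $W$, together with $\sigma$, trivializes $\theta P$ off $W$. This lifts $\theta$ to automorphisms $\tilde\theta$ of the $\mathrm{Gr}_{S,W}$, natural in $(S,W)$.

Consider $\tilde\theta$ on the factor $\mathrm{Gr}_H$ at a geometric point $y\in W_s$. Choose a section $\tau$ of $T_H\times^\mu\eta$ on the formal disc at $y$. Then $\tilde\theta$ is conjugation by the image of $\tau$ in $(T_H/\mu)[[t]]$, followed by left translation by $\sigma^{-1}\tau\in T_H((t))$.

The conjugation preserves each Schubert variety. The translation is $\mathbb A^1$-homotopic to the identity, because $H(\bar k((t)))$ is generated by root subgroups. So $\tilde\theta$ acts trivially on the fibres of $\mathcal A_{S,W}$.

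Put $n=|\mu|$. By Lemma 5.2, the endomorphism $1+\tilde\theta+\dots+\tilde\theta^{n-1}$ of $\mathcal A_{S,W}$ is invertible. By Lemma 5.1 and Proposition 3.4, $1+\theta+\dots+\theta^{n-1}$ is invertible on $M(X)$. Since $\theta^n=1$, it follows that $\theta=1$ on $M(X)$.

*Step 3: descent.* The stack $B\mu_n$ is the complement of the zero section in the $n$-th power of the tautological line bundle on $B\mathbb G_m$. For invertible $n$, the Gysin triangle therefore gives $M(B\mu_n)=\Lambda$. Thus $M(\Gamma)=M(I)$, where $I=(J_\mu)_{\rm red}$ is a finite étale group scheme of invertible order.

By Step 1, $M(Y)$ is the realization of $M(X\times\Gamma^\bullet)$. Apply Step 2 to each point of $I$. It shows that, in the homotopy category, this simplicial object is $M(X)$ tensored with the bar construction $M(I^\bullet)$.

Averaging over $I$ makes the complex of Artin motives $M(I^\bullet)$ chain homotopy equivalent to $\Lambda$. For every compact $Q$, the spectral sequence of the realization therefore collapses and gives $\operatorname{Hom}(Q,M(X))\simeq\operatorname{Hom}(Q,M(Y))$. ∎

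## 7. The corollaries

*Proof of Corollary B.* The group $GL_n$ has $z=1$, exponents $1,\dots,n-1$, and no torsion primes. So Theorem A gives (1) whenever $p\in\Lambda^\times$. In particular, it gives (1) with $\Lambda=\mathbb Z$ in characteristic zero.

In the remaining case, $k$ is perfect of positive characteristic. By [HP1, Theorem 1.1], the left side of (1) is $\operatorname{hocolim}_lM(Q_l)$. Here $Q_l$ is the smooth projective Quot scheme of subsheaves of $\mathcal O(lx)^{\oplus n}$ of rank $n$ and degree $d$. The right side of (1) is the colimit of a sequence of finite sums of motives $M(J\times C^{(\mathbf n)})\{j\}$.

Lift $(C,x)$ to the Witt vectors of $k$. All these smooth projective varieties lift, and so do the transition maps. Over the fraction field, the two colimits are isomorphic with integral coefficients, by the case already proved.

Chow motives form a full subcategory of the compact objects of $DM$. So the two sequences are isomorphic as ind-systems of Chow motives over the fraction field. Specialization of correspondences respects composition [Fu, §20.3]. Hence the ind-systems are isomorphic over $k$, and so are their homotopy colimits. ∎

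*Proof of Corollary C.* We may assume that $k$ is perfect. The Grothendieck ring of Chow motives is $K_0(DM_{\rm gm}(k,\Lambda))$ [Bon], and a variety $X$ has class $[M^c(X)]$ in it. Let $F^c$ be spanned by the classes of objects in the thick subcategory generated by the $M^c(X)(-j)$ with $j\ge\dim X+c$. The ring $\widehat K$ is the completion for this filtration. It receives the completed Grothendieck ring of varieties, in which [BD] define $[\mathrm{Bun}_G]$.

Fix $c$ and $d$. By [BD, Lemma 3.1], $\mathrm{Bun}_G^d$ has a quasi-compact open substack $[Y/GL_n]$ whose complement has codimension at least $c$. Consider the vector bundle over it associated with $n\times(n+c)$ matrices. The matrices of rank $n$ form a smooth scheme $U$, whose complement has codimension greater than $c$. By Poincaré duality,
$$[\mathrm{Bun}_G^d]\,\mathbb L^{(1-g)\dim G}\equiv[U]\,\mathbb L^{-\dim U}=[M(U)^\vee]\pmod{F^c}.$$

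Let $\mathsf Z_{<c}$ be the finite sum of the terms of $\mathsf Z$ with $m(\mathbf n)<c$. Consider the cone of
$$M(U)\to M(\mathrm{Bun}_G^d)\simeq\mathsf Z\to\mathsf Z_{<c}.$$
It is compact. By Lemma 2.2, it lies in the localizing subcategory generated by the $M(X)(j)$ with $X$ smooth and $j\ge c$. So it lies in the thick subcategory they generate [Ne], and its dual has class in $F^c$. Therefore
$$[M(U)^\vee]\equiv[\mathsf Z_{<c}^\vee]=\sum_{m(\mathbf n)<c}[C^{(\mathbf n)}]\,\mathbb L^{-\sum_in_i(e_i+1)}\pmod{F^c}.$$
Let $c\to\infty$ and sum over $d$. ∎

**Remark 7.1 (sharpness).** Let $k=\mathbb C$, and let $\ell$ be a torsion prime of $G$. Restriction to a point of $C$ shows that $BG$ is a retract of $\mathrm{Bun}_G^0$. The integral homology of $BG$ has $\ell$-torsion [Bor]. The homology of $J$, of $B\mathbb G_m$ and of each $C^{(n)}$ is torsion-free; for $C^{(n)}$ see [Mac]. Taking Betti realizations shows that the formula of Theorem A fails for $\Lambda=\mathbb Z_{(\ell)}$.
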